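\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Kbar}{\overline{\calK}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\hcrit}{\widehat{h}_{\mathrm{crit}}}
\newcommand{\hmin}{h_{\min}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Uniform realization of preperiodic portraits over function fields}
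\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a nonisotrivial rational map of degree $d\ge2$ over the function field of a curve in characteristic zero, and let $\alpha$ be a wandering point. We show that, as soon as $M+N$ exceeds a bound depending only on $d$ and the gonality of the curve, there is a place modulo which $\alpha$ has preperiod $M$ and period $N$, unless one of two evident obstructions is present. We also count these places asymptotically. For $z^d+c$, with $c$ any nonconstant function and $d$ large in terms of the genus, we find the exceptional portraits exactly. The main new ingredient is a uniform bound on the number of points of small canonical height, which also yields the function field analogue of the Morton--Silverman conjecture for $\bbP^1$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

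Let $K$ be an algebraically closed field of characteristic zero, and let $\calK$ be the function field of a smooth projective curve $X$ over $K$ of genus $g$. The \textbf{gonality} of $\calK$ is the least value of $[\calK:K(t)]$ for $t\in\calK\setminus K$. Consider a map $\phi\in\calK(z)$ of degree $d\ge2$, with iterates $\phi^n$. A point $\alpha$ has \textbf{portrait} $(M,N)$ if $M$ is the least index for which $\phi^M(\alpha)$ is periodic and $N$ is the exact period of that point. A point with infinite orbit is \textbf{wandering}. The map $\phi$ is \textbf{isotrivial} if it is conjugate over $\Kbar$ to an element of $K(z)$.

We call $v$ a place of \textbf{good reduction} if some $\PGL_2(\calK)$-conjugate of $\phi$ still has degree $d$ after reduction modulo $v$. Any two coordinates with this property differ by a transformation that is invertible modulo $v$ (see \cite{Ben}), so the portrait of a point modulo $v$ is well defined. For $z^d+c$, the places of good reduction are those at which $c$ is regular. Following Doyle \cite{Doyle2}, we say that $\alpha\in\bbP^1(\calK)$ \textbf{realizes} $(M,N)$ if it has this portrait modulo some place of good reduction.

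\begin{ques}\label{ques}
Which portraits does a wandering point fail to realize, and how does the answer depend on the map?
\end{ques}

The first half of this question was raised over number fields by Ingram and Silverman \cite{IS} and refined by Faber and Granville \cite{FG}. Over function fields, Ghioca, Nguyen, and Tucker \cite{GNT1} proved that only finitely many portraits fail, apart from two natural obstructions, and they later found places at which the relevant congruence holds to order exactly one \cite{GNT2}. Their finite set depends on $\phi$ and on $\calK$. Doyle \cite{Doyle1,Doyle2} gave a complete answer for the map $z^d+t$ over $K(t)$: apart from the case $(\alpha,M)=(0,1)$, failure occurs only for $d=2$ and $(M,N)\in\{(0,2),(1,1),(1,2),(2,2)\}$, and he lists the points concerned.

Our main result is that the exceptional set can be chosen independently of the map and of the point, and that it depends on the field only through its gonality. We write $\hhat_\phi$ for the canonical height.

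\begin{thm}\label{thm:main}
Given $d\ge2$ and $\gamma\ge1$, there are constants $C,\kappa>0$ with the following property. Suppose that $\calK$ has gonality at most $\gamma$, that $\phi\in\calK(z)$ is nonisotrivial of degree $d$, that $\alpha\in\bbP^1(\calK)$ is wandering, and that $M+N\ge C$. Then $\alpha$ realizes $(M,N)$ if and only if neither of the following holds:
\begin{itemize}
\item $\phi$ has no point of portrait $(M,N)$ in $\bbP^1(\Kbar)$;
\item $M\ge1$ and $\phi$ is totally ramified at $\phi^{M-1}(\alpha)$.
\end{itemize}
When neither holds, $\alpha$ has portrait $(M,N)$ modulo at least $\kappa d^{M+N}\max\{1,\hhat_\phi(\alpha)\}$ places of good reduction.
\end{thm}

\begin{rem}
The dependence on $\gamma$ cannot be removed. Let $f=z^d+t$, let $\alpha$ be a root of $f^{M+N}(z)-f^M(z)=1/2$, and let $\calK=K(t,\alpha)$, which has gonality at most $d^{M+N}$. Preperiodic points of $f$ are integral over $\mathbb{Z}[t]$ and $1/2$ is not, so $\alpha$ is wandering. Neither obstruction is present, yet $\alpha$ does not realize $(M,N)$.
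\end{rem}

If the genus is fixed, we can count the places asymptotically. Let $\calN(M,N)$ be the number of places of good reduction modulo which $\alpha$ has portrait $(M,N)$, and let $\calP(M,N)$ be the set of points of that portrait in $\bbP^1(\Kbar)$. For a finite set $Y\subset\bbP^1(\Kbar)$, put $\nu(Y):=\lim_{k\to\infty}d^{-k}|\phi^{-k}(Y)|$. Define
\[
Y_0:=\{\alpha\},\quad \rho_0:=\nu(Y_0);\qquad
Y_M:=\phi^{-1}(\phi^M(\alpha))\setminus\{\phi^{M-1}(\alpha)\},\quad \rho_M:=\frac{\nu(Y_M)}{d-1}\quad(M\ge1).
\]
Thus $0\le\rho_M\le1$, and $\rho_M=1$ unless the orbit of a critical point passes through $\phi^M(\alpha)$.

\begin{thm}\label{thm:count}
Given $d\ge2$, $g\ge0$, and $\epsilon>0$, there is a constant $C$ such that, for every $\calK$ of genus $g$, every nonisotrivial $\phi\in\calK(z)$ of degree $d$, and every wandering $\alpha\in\bbP^1(\calK)$,
\begin{equation}\label{eq:count}
\Bigl|\,\calN(M,N)-\rho_M\,|\calP(M,N)|\,\hhat_\phi(\alpha)\Bigr|\le\epsilon\, d^{M+N}\,\hhat_\phi(\alpha)
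\end{equation}
whenever $M+N\ge C$.
\end{thm}

For unicritical polynomials of large degree we determine the exceptional set exactly, with Doyle's $t\in K(t)$ replaced by any nonconstant function on any curve.

\begin{thm}\label{thm:uni}
Let $d\ge\max\{14,6g+8\}$, let $f(z)=z^d+c$ with $c\in\calK\setminus K$, and let $\alpha\in\calK$ be wandering. A portrait $(M,N)\notin\{(0,1),(1,1)\}$ fails to be realized by $\alpha$ if and only if $M\ge1$ and $f^{M-1}(\alpha)=0$. Each of $(0,1)$ and $(1,1)$ fails for infinitely many pairs $(c,\alpha)$ with $\alpha$ nonzero and wandering.
\end{thm}

We do not obtain explicit lists for smaller $d$, and we make no attempt to optimize the constants in Theorem~\ref{thm:main}.

The obstacle to uniformity in the method of \cite{GNT1} is that $\hhat_\phi(\alpha)$ might be very small compared with the height of $\phi$. We show that this does not happen. Let $\hmin(\phi)$ be the infimum of the heights of the $\PGL_2(\Kbar)$-conjugates of $\phi$.

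\begin{thm}\label{thm:small}
Given $d\ge2$ and $\gamma\ge1$, there are constants $B,\epsilon>0$ with the following property. If $\calK$ has gonality at most $\gamma$, and $\phi\in\calK(z)$ has degree $d$ and is neither isotrivial nor a Latt\`es map, then at most $B$ points $x\in\bbP^1(\calK)$ satisfy $\hhat_\phi(x)\le\epsilon\,\hmin(\phi)$.
\end{thm}

In particular, $\phi$ has at most $B$ preperiodic points in $\bbP^1(\calK)$. Together with the Latt\`es case \cite{NS,LY}, Theorem~\ref{thm:small} gives the function field analogues, for $\bbP^1$ in characteristic zero, of the uniform boundedness conjecture of Morton and Silverman \cite{MS} and of Silverman's conjectural lower bound for the canonical height \cite[Conj.~4.98]{Sil1}. Uniform boundedness was proved for $z^d+c$ by Doyle and Poonen \cite{DP}, and recently along every fixed one-parameter family by Ji and Xie \cite{JX}. Looper \cite{Looper} obtained both statements for polynomials under the $abcd$-conjecture, and unconditionally over function fields for unicritical polynomials of degree at least five.

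The proof of Theorem~\ref{thm:small} shows that all points of small height satisfy one differential equation, and then that this equation cannot be preserved by $\phi$. Constraining curves on a surface by symmetric differentials is an idea of Grauert \cite{Grauert} and Bogomolov \cite{Bog}. The positivity we use reflects the principle, established in \cite{JX} by other means, that bifurcation forces preimage curves to have large genus. Differential equations were applied to orbits over function fields by Hindes and Jones \cite{HJ}.

The article is organized as follows. Section~\ref{sec:prelim} contains height estimates and the results we quote. Theorem~\ref{thm:small} is proved in \S\ref{sec:small}. In \S\ref{sec:general} we deduce Theorems~\ref{thm:main} and~\ref{thm:count}; the counting there adapts the strategy of \cite{GNT1,GNT2}. For Latt\`es maps, and only for them, these two theorems rely on the preprint \cite{LY} of Looper and Yap. Section~\ref{sec:uni}, which is independent of \S\S\ref{sec:small}--\ref{sec:general}, contains the proof of Theorem~\ref{thm:uni}.

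\section{Preliminaries}\label{sec:prelim}

Results quoted over $\mathbb{C}$ hold over $K$ by the Lefschetz principle.

\subsection{Valuations and heights}
We normalize each place $v$ so that $v(\calK^\times)=\mathbb{Z}$, put $|\cdot|_v=e^{-v(\cdot)}$, and fix an extension of $v$ to $\Kbar$. The height on $\bbP^n(\calK)$ is $h(x_0:\cdots:x_n)=\sum_v\log\max_i|x_i|_v$. It extends to $\bbP^n(\Kbar)$ by computing over a finite extension and dividing by the degree. The height of a rational map, or of a binary form, is that of its vector of coefficients. If $\phi\in\calK(z)$ is nonisotrivial, then $h(\phi)\ge1$.

The ultrametric inequality gives $h(\phi\circ\psi)\le h(\phi)+\deg(\phi)h(\psi)$. The usual resultant argument \cite[\S3.2]{Sil1} gives $-(2d-1)h(\phi)\le h(\phi(x))-dh(x)\le h(\phi)$, and shows that $\phi$, in the given coordinate, drops in degree modulo at most $2dh(\phi)$ places. Consequently $\hhat_\phi(x)=\lim d^{-n}h(\phi^n(x))$ satisfies
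\begin{equation}\label{eq:hhat}
|\hhat_\phi(x)-h(x)|\le3h(\phi)\qquad\text{for all }x\in\bbP^1(\Kbar).
\end{equation}

\begin{lem}\label{lem:normal}
We have $h(\phi)\le(9d+10)\hmin(\phi)+(d+1)\bigl(\hhat_\phi(0)+\hhat_\phi(1)+\hhat_\phi(\infty)\bigr)$.
\end{lem}

\begin{proof}
Write $\phi=\sigma\circ\psi\circ\sigma^{-1}$ with $\sigma\in\PGL_2(\Kbar)$, so that $h(\phi)\le h(\psi)+(d+1)h(\sigma)$. The coefficients of $\sigma$ are trilinear in the homogeneous coordinates of $\sigma^{-1}(0)$, $\sigma^{-1}(1)$, and $\sigma^{-1}(\infty)$. By \eqref{eq:hhat} for $\psi$, it follows that $h(\sigma)\le\hhat_\phi(0)+\hhat_\phi(1)+\hhat_\phi(\infty)+9h(\psi)$. Now take the infimum over $\psi$.
\end{proof}

The next lemma lets us trade gonality for genus.

\begin{lem}\label{lem:genus}
Suppose that $[\calK:K(t)]\le\gamma$. Let $\calK'$ be the subfield generated over $K(t)$ by a set of elements of height at most $b$. Then the genus of $\calK'$ is at most $\gamma^2b/[\calK:\calK']$.
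\end{lem}

\begin{proof}
At most $\gamma$ of the given elements suffice to generate $\calK'$, so $\calK'=K(t,u)$ for some $K$-linear combination $u$ of them. The height of $u$ relative to $\calK'$ is at most $\gamma b/[\calK:\calK']$. If $u$ is constant, the genus is zero. Otherwise Riemann's inequality bounds it by $([\calK':K(t)]-1)([\calK':K(u)]-1)$.
\end{proof}

\subsection{The critical height}
Let $R_\phi=\sum(e_y-1)[y]$ be the ramification divisor of $\phi$. We extend heights additively to divisors and set $\hcrit(\phi):=\hhat_\phi(R_\phi)$. We use two rigidity theorems.

\begin{thm}[McMullen {\cite[Thm.~2.2, Cor.~2.3]{McM}}]\label{thm:mcm}
If the multipliers of all periodic points of $\phi$ lie in $K$, then $\phi$ is isotrivial or a Latt\`es map.
\end{thm}

\begin{thm}[Ingram {\cite[Thm.~1]{Ing}}, with {\cite[p.~103]{Sil2}}]\label{thm:ing}
There is a constant $c(d)$ such that every non-Latt\`es $\psi\in\Qbar(z)$ of degree $d$ satisfies $\hmin(\psi)\le c(d)(\hcrit(\psi)+1)$, where the heights are absolute logarithmic heights over $\Qbar$.
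\end{thm}

\begin{cor}\label{cor:ing}
There is a constant $C_0=C_0(d)$ such that $\hmin(\phi)\le C_0\hcrit(\phi)$ for every non-Latt\`es $\phi\in\calK(z)$ of degree $d$.
\end{cor}

\begin{proof}
The constants $c_i$ below depend only on $d$. Put $\Gamma_\psi=R_\psi+[0]+[1]+[\infty]$. Over $\Qbar$, the estimate \eqref{eq:hhat} and Lemma~\ref{lem:normal} hold up to additive constants. Hence, for non-Latt\`es $\psi\in\Qbar(z)$ and all $k\ge1$,
\[
h(\psi)\le c_1(\hhat_\psi(\Gamma_\psi)+1),\qquad
|\hhat_\psi(\Gamma_\psi)-d^{-k}h(\psi^k_*\Gamma_\psi)|\le c_2d^{-k}(h(\psi)+1).
\]
We may take $c_2\ge3(2d+1)$, so that the second estimate also holds over $\calK$, without the term $+1$. Fixing $k$ with $c_1c_2d^{-k}\le1/4$, we get
\begin{equation}\label{eq:weil}
h(\psi)\le2c_1d^{-k}h(\psi^k_*\Gamma_\psi)+c_3.
\end{equation}

Now let $\phi$ be as in the statement. After extending $\calK$ and conjugating, we may assume that the critical points are rational and that $0,1,\infty$ are preperiodic. We claim that \eqref{eq:weil} holds for $\phi$ with $c_3=0$. The Latt\`es maps of degree $d$ form a constructible set defined over $\mathbb{Q}$ (see \cite{Mil2}), so a general specialization of $\phi$ is not Latt\`es. If $K=\Qbar$, apply \eqref{eq:weil} to the specialization at $s\in X(\Qbar)$, divide by a Weil height $h_X(s)$ attached to a divisor of degree one, and let $h_X(s)\to\infty$. Since $h(y(s))/h_X(s)\to h(y)$ for each $y\in\bbP^n(\calK)$, the claim follows. In general, $X$, $\phi$, and the critical points are defined over a finitely generated $\Qbar$-subalgebra of $K$. Specializing at a general closed point of this algebra preserves the finitely many heights in \eqref{eq:weil}, which are degrees of maps from $X$ to projective spaces. This reduces the claim to the case $K=\Qbar$.

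The claim gives $h(\phi)\le2c_1\hhat_\phi(\Gamma_\phi)+\frac12h(\phi)$, and $\hhat_\phi(\Gamma_\phi)=\hcrit(\phi)$. Take $C_0=4c_1$.
\end{proof}

\subsection{Preimages and preperiodic points}
For a finite set $Y$ we have $d|Y|-(2d-2)\le|\phi^{-1}(Y)|\le d|Y|$. By induction, $\nu(Y)$ exists, and for all $k\ge0$,
\begin{equation}\label{eq:pre}
d^k(|Y|-2)\le|\phi^{-k}(Y)|\le d^k|Y|,\qquad |\phi^{-k}(Y)|-2\le d^k\nu(Y)\le|\phi^{-k}(Y)|.
\end{equation}

\begin{lem}\label{lem:points}
The following hold, with all constants depending only on $d$.
\begin{enumerate}
\item If $y$ is not periodic, then $\nu(\{y\})\ge d^{-4}$.
\item $|\calP(0,N)|=d^N+O(d^{N/2})$, and $|\calP(M,N)|=(d-1)d^{M+N-1}+O(d^{M+N/2})$ for $M\ge1$.
\item If $\calP(M,N)$ is nonempty, then $|\calP(M,N)|\gg d^{M+N}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), put $n_i=|\phi^{-i}(y)|$. The sets $\phi^{-i}(y)$ are pairwise disjoint, so
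\[
2d-2\ge\sum_{i=0}^3(dn_i-n_{i+1})\ge4d-3-n_4.
\]
Thus $n_4\ge3$, and \eqref{eq:pre} applies.

For (2), note that $\phi^N$ has $d^N+1$ fixed points counted with multiplicity, of which $O(d^{N/2})$ distinct ones have period less than $N$. A fixed point of multiplicity $m>1$ has $m-1$ attracting petals. These petals fall into cycles of length dividing $N$, and each cycle attracts a critical point \cite[\S10]{Mil1}. The total excess multiplicity is therefore at most $(2d-2)N$, which proves the first formula. The second follows from \eqref{eq:pre}, since $\calP(1,N)=\phi^{-1}(\calP(0,N))\setminus\calP(0,N)$ and $\calP(M,N)=\phi^{-(M-1)}(\calP(1,N))$.

Part (3) follows from (2) when $N$ is large. For bounded $N$ it is trivial if $M=0$, and for $M\ge1$ it follows from (1) applied to a point of $\calP(1,N)$.
\end{proof}

\begin{lem}\label{lem:lift}
Suppose that the reduction $\widetilde\phi$ of $\phi$ modulo $v$ has degree $d$. Then reduction maps $\phi^{-1}(y)$ onto $\widetilde\phi^{-1}(\widetilde y)$, and every point of portrait $(M,N)$ for $\widetilde\phi$ is the reduction of a point of $\calP(M,N)$.
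\end{lem}

\begin{proof}
The binary forms defining $\phi(z)=y$ and $\phi^{M+N}(z)=\phi^M(z)$ reduce to the corresponding nonzero forms for $\widetilde\phi$, so their roots lift. Reduction cannot increase the preperiod or the period.
\end{proof}

\subsection{Two extensions of the $abc$-theorem}

\begin{thm}[Brownawell--Masser \cite{BM}]\label{thm:bm}
Let $u_1,\dots,u_4\in\calK^\times$ have sum zero and no vanishing proper subsum. If all their zeros and poles lie in a finite set $S$, then $h(u_1:\cdots:u_4)\le3(|S|+\max\{2g-2,0\})$.
\end{thm}

\begin{thm}[Yamanoi {\cite[Thm.~2]{Yam}}, with $\epsilon=1$]\label{thm:yam}
For each $q\ge3$ there is a constant $C(q)$ such that, for every $\calK$ and all distinct $x,a_1,\dots,a_q\in\bbP^1(\calK)$,
\[
(q-3)h(x)\le\sum_{i=1}^q|\{v:x\equiv a_i\bmod v\}|+C(q)\bigl(\max_ih(a_i)+g+1\bigr).
\]
\end{thm}

For a finite Galois-stable set $T\subset\bbP^1(\Kbar)$ and a point $x\in\bbP^1(\calK)\setminus T$, let $n(x,T)$ be the number of places of $\calK$ modulo which $x$ is congruent to a point of $T$.

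\begin{lem}\label{lem:yam}
Suppose that $T$ has $q$ elements, each of height at most $b$. Then reduction is injective on $T$ at all but at most $2q^2b$ places, and
\[
(q-3)h(x)-O_q(b+g+1)\le n(x,T)\le q(h(x)+b).
\]
\end{lem}

\begin{proof}
The binary form $G$ over $\calK$ with roots $T$ has height at most $qb$, by Gauss's lemma. Its value at $x$ is a nonzero section of a line bundle of degree $qh(x)+h(G)$, which gives the upper bound. In the same way, its discriminant shows that the set $Z$ of places where reduction is not injective on $T$ has at most $2q^2b$ elements.

For the lower bound we may assume $q\ge3$. The field $\calL=\calK(T)$ has degree $r\le q!$ over $\calK$ and is unramified outside $Z$, so its genus is at most $r(g+|Z|)$. Apply Theorem~\ref{thm:yam} over $\calL$, observe that the sum appearing there is at most $r(n(x,T)+q|Z|)$, and divide by $r$.
\end{proof}

\section{Points of small height}\label{sec:small}

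Fix $\tau\in\calK\setminus K$ and let $\partial=d/d\tau$. This derivation extends uniquely to $\Kbar$, and its field of constants is $K$.

\subsection{A differential equation}
For $f\in\calK(z)$, let $W(f):=h(f_*R_f)$ be the sum of the heights of the critical values, counted with multiplicity.

\begin{prop}\label{prop:ode}
Let $f\in\calK(z)$ have degree $D\ge2$, let $b\ge0$ be an integer, and suppose that
\begin{equation}\label{eq:W}
W(f)\ge10h(f)+48D(g+b+1).
\end{equation}
Then there is a nonzero $P\in\calK[z,V]$, of total degree at most $4D$ and of degree at most two in $V$, such that $P(x,\partial x)=0$ for every $x\in\calK$ with $h(f(x))\le b$.
\end{prop}

\begin{proof}
On $S_0=X\times\bbP^1$, let $F$ be a fiber of the projection to $X$ and let $\Sigma=X\times\{\mathrm{pt}\}$. Then $K_{S_0}\equiv(2g-2)F-2\Sigma$. Viewed as a rational function on $S_0$, the map $f$ defines a pencil without fixed components, whose members are numerically equivalent to $D\Sigma+h(f)F$. Resolve its base points by $\delta$ successive blow-ups, at which the pencil has multiplicities $\mu_1,\dots,\mu_\delta\ge1$. We obtain a smooth surface $S$ with morphisms $p:S\to X$ and $f:S\to\bbP^1$. Let $H$ be a fiber of $f$, and continue to write $F$ for a fiber of $p$. Thus $H^2=F^2=0$, $H\cdot F=D$, and $K_S\cdot F=-2$.

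We compute $K_S\cdot H$ in two ways. The blow-up formula gives
\[
K_S\cdot H=D(2g-2)-2h(f)+\textstyle\sum\mu_i.
\]
On the other hand, $\pi=(p,f):S\to S_0$ is generically finite of degree $D$, with $\pi^*\Sigma=H$. Writing $K_S=\pi^*K_{S_0}+R$ with $R$ the effective ramification divisor, we get
\[
K_S\cdot H=D(2g-2)+r,\qquad r:=R\cdot H.
\]
The horizontal part of $R$ is the closure of $R_f$. The component through a critical point $y$ meets $H$ in $[\calK(y):\calK]\,h(f(y))$ points, counted with multiplicity. Since $H$ is nef, we conclude that
\begin{equation}\label{eq:delta}
r\ge W(f)\qquad\text{and}\qquad\delta\le\textstyle\sum\mu_i=r+2h(f).
\end{equation}

Put $m=4(g+b)$, $L=4H-mF$, and $\mathcal{E}=\Sym^2\Omega_S\otimes\calO_S(L)$. The Chern roots of $\Sym^2\Omega_S$ have sum $3K_S$, and their squares have sum $5K_S^2-8c_2(S)$. Riemann--Roch therefore gives
\[
\chi(\mathcal{E})=3\chi(\calO_S)+K_S^2-4c_2(S)+\tfrac32L\cdot(L+K_S).
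\]
Here $\chi(\calO_S)=1-g$, $K_S^2=8(1-g)-\delta$, and $c_2(S)=4(1-g)+\delta$. Also $L^2=-8mD$ and $L\cdot K_S=8D(g-1)+4r+2m$. Using \eqref{eq:delta} and then \eqref{eq:W}, we find
\begin{align*}
\chi(\mathcal{E})&=(12D+5)(g-1)+6r-5\delta-(12D-3)m\\
&\ge W(f)-10h(f)-48D(g+b)-17D>0.
\end{align*}
By Serre duality, $H^2(S,\mathcal{E})$ is dual to $H^0(S,\Sym^2T_S\otimes\calO_S(K_S-L))$. On a general fiber of $p$, the bundle $T_S$ restricts to $\calO(2)\oplus\calO$, so the last bundle restricts to a sum of line bundles of degree at most $2-4D<0$. Hence $H^2(S,\mathcal{E})=0$, and $\mathcal{E}$ has a nonzero global section $\omega$.

On the generic fiber $\bbP^1_\calK$ of $p$ we have $\calO_S(L)\cong\calO(4D\cdot\infty)$, and so
\[
\omega=A_0(z)\,d\tau^2+A_1(z)\,d\tau\,dz+A_2(z)\,dz^2,\qquad A_i\in\calK[z],\quad\deg A_i\le4D-2i.
\]
Set $P=A_0+A_1V+A_2V^2$. An element $x\in\calK$ defines a section $s:X\to S$, and $s^*\omega$ is a global section of $\Omega_X^{\otimes2}\otimes s^*\calO_S(L)$. This line bundle has degree $4g-4+4h(f(x))-m$, which is negative if $h(f(x))\le b$. In that case $s^*\omega=0$, which says that $P(x,\partial x)=0$.
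\end{proof}

\subsection{The equation is not invariant}
For $\psi\in\Kbar(z)$, let $\psi'$ be the derivative in $z$, and let $\psi^\partial$ be the result of differentiating with respect to $\tau$ with $z$ held fixed. Thus $\partial(\psi(y))=\psi'(y)\partial y+\psi^\partial(y)$.

\begin{lem}\label{lem:inv}
Let $\psi\in\Kbar(z)$ have degree at least two. If some $U\in\Kbar(z)$ satisfies
\begin{equation}\label{eq:inv}
U\circ\psi=\psi'U+\psi^\partial,
\end{equation}
then the multiplier of every periodic point of $\psi$ lies in $K$.
\end{lem}

\begin{proof}
Equation \eqref{eq:inv} says that the derivation of $\Kbar(z)$ that extends $\partial$ and sends $z$ to $U$ commutes with the substitution $u\mapsto u\circ\psi$. The existence of such a derivation is unaffected by conjugating $\psi$, and it passes to iterates. It is therefore enough to treat a fixed point at $0$, say $\psi(z)=\lambda z+O(z^2)$. We may assume that $\lambda$ is neither zero nor a root of unity.

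If $U$ had order $k\le0$ at $0$, then the terms of order $k$ in \eqref{eq:inv} would give $\lambda^k=\lambda$, a contradiction. Hence $U=az+O(z^2)$ for some $a\in\Kbar$. The linear terms now give $a\lambda=\lambda a+\partial\lambda$, so $\lambda\in K$.
\end{proof}

\begin{lem}\label{lem:zero}
Suppose that $\phi$ is neither isotrivial nor Latt\`es. Let $P\in\calK[z,V]$ be nonzero, of total degree at most $n$ and of degree at most two in $V$, and let $Z=\{y\in\calK:P(y,\partial y)=0\}\cup\{\infty\}$. Then the number of points $x$ with $x,\phi(x),\phi^2(x)\in Z$ is bounded in terms of $d$ and $n$.
\end{lem}

\begin{proof}
Over $\Kbar$, write $P$ as the product of a polynomial $A(z)$ and at most two irreducible polynomials involving $V$. There are at most $(1+d+d^2)(n+1)$ points $x$ for which one of $x,\phi(x),\phi^2(x)$ is $\infty$ or a root of $A$. For any other $x$ being counted, two of the three corresponding pairs $(y,\partial y)$ are zeros of the same irreducible factor $Q$. Thus there are $y\in\{x,\phi(x)\}$ and $\psi\in\{\phi,\phi^2\}$ such that $(y,\partial y)$ is a common zero of $Q$ and
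\[
Q^\psi(z,V):=w(z)^{2n}\,Q\bigl(\psi(z),\psi'(z)V+\psi^\partial(z)\bigr),
\]
where $w$ is the denominator of $\psi$. This is a polynomial of degree bounded in terms of $d$ and $n$. By B\'ezout's theorem, it suffices to show that $Q$ does not divide $Q^\psi$.

Suppose that it does. As polynomials in $V$ over $\Kbar(z)$, the two have the same degree, hence the same roots. Let $U\in\Kbar(z)$ be the mean of the roots of $Q$. The mean of the roots of $Q^\psi$ is $(U\circ\psi-\psi^\partial)/\psi'$, so \eqref{eq:inv} holds. By Lemma~\ref{lem:inv}, all multipliers of $\psi$ lie in $K$. Since $K$ is algebraically closed, so do those of $\phi$, contrary to Theorem~\ref{thm:mcm}.
\end{proof}

\subsection{The height bound}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $C_1=(12d+13)C_0$, fix an integer $j\ge C_1(192\gamma^2+256)$, and put $D=d^j$ and $\epsilon=d^{-j-2}$. Let $Y$ be the set of $x\in\bbP^1(\calK)$ with $\hhat_\phi(x)\le\epsilon\,\hmin(\phi)$. We may assume that $|Y|\ge3$, and then, after conjugating, that $0,1,\infty\in Y$. Lemma~\ref{lem:normal} and Corollary~\ref{cor:ing} give
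\[
h(\phi)\le C_1\hcrit(\phi).
\]

By \eqref{eq:hhat}, the points of $Y$ have height at most $4h(\phi)$. Choose $t$ with $[\calK:K(t)]\le\gamma$, and replace $\calK$ by the subfield generated over $K(t)$ by the finite points of $Y$ and the ratios of the coefficients of $\phi$. This rescales all heights by the same factor. By Lemma~\ref{lem:genus}, we now have $g\le4\gamma^2h(\phi)$. Recall also that $h(\phi)\ge1$.

Let $f=\phi^j$, so that $h(f)\le Dh(\phi)$ and $R_f=\sum_{i=0}^{j-1}(\phi^i)^*R_\phi$. Since $f_*(\phi^i)^*R_\phi=d^i\phi^{j-i}_*R_\phi$, each of the $j$ terms contributes $D\hcrit(\phi)$ to $\hhat_\phi(f_*R_f)$. As $R_f$ has degree $2D-2$, the estimate \eqref{eq:hhat} gives
\[
W(f)\ge jD\hcrit(\phi)-6Dh(\phi)\ge(192\gamma^2+250)Dh(\phi).
\]
Hence \eqref{eq:W} holds with $b=4h(\phi)$. Let $P$ be the polynomial given by Proposition~\ref{prop:ode}.

If $x\in Y$ and $y\in\{x,\phi(x),\phi^2(x)\}$, then $\hhat_\phi(f(y))\le h(\phi)$, so $h(f(y))\le b$. Thus $y=\infty$ or $P(y,\partial y)=0$. Lemma~\ref{lem:zero} now bounds $|Y|$ in terms of $d$ and $D$.
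\end{proof}

To include Latt\`es maps, we use the one-dimensional case of a theorem of Looper and Yap.

\begin{thm}[{\cite[Thm.~1.2]{LY}}]\label{thm:ly}
For each $\gamma$ there is a constant $c(\gamma)>0$ such that, if $\calK$ has gonality at most $\gamma$ and $E/\calK$ is an elliptic curve with $j(E)\notin K$, then every nontorsion point of $E(\calK)$ has N\'eron--Tate height at least $c(\gamma)h(j(E))$.
\end{thm}

\begin{cor}\label{cor:lang}
There is a constant $A_0=A_0(d,\gamma)$ with the following property. Suppose that $\calK$ has gonality at most $\gamma$, that $\phi\in\calK(z)$ is nonisotrivial of degree $d$, and that $\alpha\in\bbP^1(\calK)$ is wandering. In the coordinate in which $\alpha,\phi(\alpha),\phi^2(\alpha)$ are $0,1,\infty$, we have $h(\phi)\le A_0\hhat_\phi(\alpha)$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:normal}, it suffices to show that $\hmin(\phi)\ll_{d,\gamma}\hhat_\phi(\alpha)$. Suppose first that $\phi$ is not Latt\`es, and take $B$ in Theorem~\ref{thm:small} to be an integer. The $B+1$ points $\alpha,\dots,\phi^B(\alpha)$ are distinct, so $d^B\hhat_\phi(\alpha)>\epsilon\,\hmin(\phi)$.

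A nonisotrivial Latt\`es map is flexible \cite{Mil2}. That is, it is conjugate to the map induced on the $x$-coordinate of $E:y^2=x(x-1)(x-\lambda)$ by $P\mapsto mP+T$, where $m^2=d$, $2T=O$, and $\lambda\notin K$. The postcritical set is then $\{0,1,\lambda,\infty\}$. Over an extension of degree at most $24$ the four postcritical points of $\phi$ are rational, and so is the conjugacy. Over a further extension of degree at most two, $\alpha=x(P)$ for a nontorsion rational point $P$. The resulting field has gonality at most $48\gamma$. Now $\hhat_\phi(\alpha)$ is a fixed multiple of the N\'eron--Tate height of $P$, while $\hmin(\phi)\ll_dh(\lambda)=h(j(E))/6$. Apply Theorem~\ref{thm:ly}.
\end{proof}

\section{The general case}\label{sec:general}

We first prove the asymptotic formula under a hypothesis on heights, which Corollary~\ref{cor:lang} will then supply. Write $\alpha_n=\phi^n(\alpha)$ and $\eta=\hhat_\phi(\alpha)$.

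\begin{prop}\label{prop:count}
Given $d\ge2$ and $A,\epsilon>0$, there is a constant $C$ such that \eqref{eq:count} holds whenever $h(\phi)+g+1\le A\eta$ and $M+N\ge C$.
\end{prop}

\begin{proof}
Fix $k\ge1$ with $7d^{-k}\le\epsilon/2$. Implied constants may depend on $d$, $A$, and $k$. By \eqref{eq:hhat}, we have $h(y)=\hhat_\phi(y)+O(\eta)$ for all $y$. There are $O(\eta)$ places at which $\phi$ drops in degree in the given coordinate, and we discard them.

\smallskip
\emph{Large $N$.} Suppose that $N>k$. Put $m=\min\{M,1\}$, $T=\phi^{-k}(Y_M)$, and $x=\alpha_{M+N-m-k}$. The set $T$ is Galois-stable and has at most $d^{k+1}$ elements. These have canonical height $d^{M-m-k}\eta$, so $x\notin T$. By Lemma~\ref{lem:lift}, the point $x$ is congruent to a point of $T$ modulo $v$ exactly when
\begin{equation}\label{eq:cong}
\alpha_{M+N-m}\text{ is congruent to a point of }Y_M\text{ modulo }v.
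\end{equation}

Suppose that $\alpha$ has portrait $(M,N)$ modulo $v$. Then \eqref{eq:cong} is clear for $M=0$. For $M\ge1$ it follows from Lemma~\ref{lem:lift}, because $\alpha_{M+N-1}$ reduces to a preimage of $\widetilde\alpha_M$ other than $\widetilde\alpha_{M-1}$. Conversely, \eqref{eq:cong} implies $\alpha_{M+N}\equiv\alpha_M$. The portrait of $\alpha$ modulo $v$ is then $(M,N)$, unless $\alpha_{M+i}\equiv\alpha_M$ for some $1\le i\le N/2$, or else $M\ge1$ and $\alpha_{M-1}$ is congruent to a point of $Y_M$. By the upper bound in Lemma~\ref{lem:yam}, these exceptions account for $O(d^{M+N/2}\eta)$ places. Therefore
\[
\calN(M,N)=n(x,T)+O(d^{M+N/2}\eta).
\]
Lemma~\ref{lem:yam} and \eqref{eq:pre} now give
\[
\bigl|\calN(M,N)-\nu(Y_M)d^{M+N-m}\eta\bigr|\le3d^{M+N-k}\eta+O(d^{M+N/2}\eta).
\]
By Lemma~\ref{lem:points}(2), $\nu(Y_M)d^{M+N-m}=\rho_M|\calP(M,N)|+O(d^{M+N/2})$. Hence there is an $N_0=N_0(d,A,\epsilon)$ such that \eqref{eq:count} holds for all $N\ge N_0$ and all $M$.

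\smallskip
\emph{Bounded $N$.} Now suppose that $N<N_0$ and $M\ge k$, and allow implied constants to depend on $N_0$. Put $T=\calP(k,N)$ and $x=\alpha_{M-k}$. As $k\ge1$, the point $\alpha$ has portrait $(M,N)$ modulo $v$ exactly when $x$ has portrait $(k,N)$ modulo $v$. If this happens, then $x$ is congruent to a point of $T$, by Lemma~\ref{lem:lift}. The converse holds whenever reduction is injective on the union of the orbits of the points of $T$. That union is a Galois-stable set of $O(1)$ points of height $O(\eta)$, so injectivity fails at only $O(\eta)$ places. Thus $\calN(M,N)=n(x,T)+O(\eta)$. Since $\calP(M,N)=\phi^{-(M-k)}(T)$, Lemma~\ref{lem:yam} and \eqref{eq:pre} give
\[
\bigl|\calN(M,N)-|\calP(M,N)|\,\eta\bigr|\le3d^{M-k}\eta+O(\eta).
\]

It remains to see that $\rho_M$ is close to $1$. The critical points of $\phi$ are the roots of a form of height at most $2h(\phi)$, so their canonical heights are $O(\eta)$. Since $\hhat_\phi(\alpha_M)=d^M\eta$, the map $\phi^{k+1}$ is unramified over $\alpha_M$ once $M$ is large. Then $|\phi^{-k}(Y_M)|=(d-1)d^k$, and \eqref{eq:pre} gives $0\le1-\rho_M\le2d^{-k}$. As $|\calP(M,N)|\le2d^{M+N}$, the left side of \eqref{eq:count} is at most $7d^{M+N-k}\eta+O(\eta)$. This proves \eqref{eq:count} for all large $M$.
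\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The gonality of $\calK$ is at most $g+1$, and both sides of \eqref{eq:count} are invariant under conjugation by $\PGL_2(\calK)$. In the coordinate of Corollary~\ref{cor:lang} we have $1\le h(\phi)\le A_0\eta$. Apply Proposition~\ref{prop:count} with $A=(g+2)A_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\calP(M,N)$ is empty, then $(M,N)$ is not realized, by Lemma~\ref{lem:lift}. Suppose that $M\ge1$ and $\phi$ is totally ramified at $\alpha_{M-1}$. Modulo any place of good reduction, $\widetilde\alpha_{M-1}$ is then the only preimage of $\widetilde\alpha_M$, so it is periodic whenever $\widetilde\alpha_M$ is. Again $(M,N)$ is not realized.

Now assume that neither obstruction is present. Then $Y_M$ contains a wandering point and $\calP(M,N)$ is nonempty. By Lemma~\ref{lem:points}(1) and (3), there is a $\kappa_0=\kappa_0(d)>0$ such that
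\[
\rho_M|\calP(M,N)|\ge2\kappa_0d^{M+N}.
\]
Work in the coordinate of Corollary~\ref{cor:lang}, so that $\alpha=0$. Choose $t$ with $[\calK:K(t)]\le\gamma$, and let $\calK'$ be generated over $K(t)$ by the ratios of the coefficients of $\phi$. Use primes for heights and genus relative to $\calK'$. We have $1\le h'(\phi)\le A_0\eta'$, and $g'\le\gamma^2h'(\phi)$ by Lemma~\ref{lem:genus}. Proposition~\ref{prop:count} therefore applies over $\calK'$, with $A=(\gamma^2+2)A_0$ and $\epsilon=\kappa_0$.

For $M+N$ large in terms of $d$ and $\gamma$, it yields at least $\kappa_0d^{M+N}\eta'$ places of $\calK'$ of good reduction modulo which $\alpha$ has portrait $(M,N)$. Each of them lies below a place of $\calK$ with the same property. Finally, $\eta'\ge\max\{1/A_0,\eta/\gamma\}$.
\end{proof}

\section{The unicritical case}\label{sec:uni}

Let $f$, $c$, and $\alpha$ be as in Theorem~\ref{thm:uni}, and write $\alpha_n=f^n(\alpha)$. With $g_0=\max\{2g-2,0\}$, the hypothesis on the degree reads $d\ge14+3g_0$. Let $S$ be the set of places at which $\alpha$ or $c$ has a pole. The idea is that the heights along the orbit grow rapidly from the first step on; related arguments for large $d$ appear in \cite{Looper,DH}.

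\subsection{Growth of heights}
Put $r_v=\max\{1,|c|_v^{1/d}\}$. If $|y|_v>r_v$, then $|f(y)|_v=|y|_v^d$. If $r_v>1$ and $|y|_v<r_v$, then $|f(y)|_v=r_v^d$. These two facts show that
\[
\max\{1,|\alpha_i|_v,|\alpha_n|_v\}=\max\{r_v,|\alpha_n|_v\}\qquad(0\le i<n).
\]
This quantity exceeds $1$ exactly when $v\in S$. For $n\ge1$, the positive integer
\[
\ell_n:=h(1:\alpha_i:\alpha_n)
\]
is therefore independent of the choice of $i<n$. Each of $|S|$, $h(\alpha_i)$, $h(\alpha_n)$, and $h(\alpha_n-\alpha_i)$ is at most $\ell_n$, and $\ell_n\le h(\alpha_n)+h(\alpha_{n-1})$.

\begin{lem}\label{lem:growth}
For all $n\ge1$ we have $\ell_{n+1}\ge(d-3)\ell_n-g_0\ge11\ell_n$.
\end{lem}

\begin{proof}
Put $x=\alpha_{n-1}$ and $y=\alpha_n$. Then $y^d-x^d=\alpha_{n+1}-\alpha_n$ is nonzero and has height at most $\ell_{n+1}$. If $x=0$ or $w=y/x$ is constant, this height equals $d\ell_n$. Otherwise, for $v\in S$,
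\[
\log|y^d-x^d|_v=d\log\max\{|x|_v,|y|_v\}-e_v,
\]
where $e_v$ is the ramification index of $w:X\to\bbP^1$ at $v$ if $w(v)^d=1$, and is zero if not. By Riemann--Hurwitz, $\sum_{v\in S}e_v\le|S|+2h(w)+g_0\le3\ell_n+g_0$. Summing over $S$ proves the lemma.
\end{proof}

\subsection{Strictly preperiodic points}

\begin{prop}\label{prop:uni1}
If $M\ge1$, $(M,N)\ne(1,1)$, and $\alpha_{M-1}\ne0$, then $\alpha$ realizes $(M,N)$.
\end{prop}

\begin{proof}
Put $n=M+N-1\ge2$ and $u=\alpha_n/\alpha_{M-1}$. Then $h(u)\ge\ell_n-2\ell_{n-1}\ge\frac9{11}\ell_n$. By Riemann--Hurwitz, the number of places at which $u$ reduces to a $d$th root of unity other than $1$ is at least
\[
(d-1)h(u)-(2h(u)+g_0)\ge9\ell_n.
\]
Discard the places in $S$, the zeros of $\alpha_{M-1}$, and the zeros of $\alpha_{M+i}-\alpha_M$ for $1\le i<N$. By Lemma~\ref{lem:growth}, this removes at most $\ell_1+\ell_{n-1}+\sum_{i=1}^n\ell_i<2\ell_n$ places. Modulo any remaining place, $\alpha_M$ has period exactly $N$, and its periodic preimage $\alpha_n$ differs from $\alpha_{M-1}$. Thus $\alpha$ has portrait $(M,N)$ there.
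\end{proof}

\subsection{Periodic points}

\begin{prop}\label{prop:uni0}
If $N\ge2$, then $\alpha$ realizes $(0,N)$.
\end{prop}

\begin{proof}
Put $y=\alpha_{N-1}$, $e=\alpha_1-\alpha$, $E=\alpha_N-\alpha$, and $\ell=\ell_{N-1}$. Then
\begin{equation}\label{eq:four}
y^d-\alpha^d+e-E=0.
\end{equation}

Suppose first that no term and no proper subsum of \eqref{eq:four} vanishes. Let $S'$ be the union of $S$ and the zeros of $\alpha$, $y$, $e$, and $E$. Modulo a zero of $E$ outside $S$, the point $\alpha$ has period $N$, or period $1$, or a period $i$ with $2\le i\le N-2$. Period $1$ occurs only at zeros of $e$. Hence
\[
|S'|\le\calN(0,N)+3\ell_1+\ell+\sum_{2\le i\le N-2}\ell_i\le\calN(0,N)+4\ell,
\]
where for $N\ge3$ we used Lemma~\ref{lem:growth}. On the other hand,
\[
h(y^d:\alpha^d:e:E)\ge h(1:\alpha^d:y^d)-h(e)\ge(d-1)\ell.
\]
Theorem~\ref{thm:bm} gives $3\calN(0,N)\ge(d-13)\ell-3g_0>0$, as required.

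We turn to the degenerate cases. Since $\alpha$ is wandering, $e$, $E$, and $y^d-\alpha^d$ are nonzero. The possibilities left are $\alpha=0$, $\alpha^d=e$, $y=0$, and $y^d=-e$.

In the first two cases, $\alpha$ is $0$ or $c=f(0)$. There is a $c_0\in K$ for which $0$ has period $N$ under $z^d+c_0$ \cite[Thm.~1.3]{Doyle1}, and any place at which $c$ takes the value $c_0$ will do.

In the last two cases, $h(y)\le\ell_1/d$. For $N\ge3$ we have $h(y)\ge\ell_{N-1}-\ell_{N-2}\ge10\ell_1$, so in fact $N=2$. If $y=0$, then $c=-\alpha^d$, so $\alpha$ is nonconstant, and $\alpha$ has period two modulo any zero of $\alpha^{d-1}+1$. If $y^d=-e$, then $\alpha=y^d+y$ and $c=y-\alpha^d$, so $y$ is nonconstant. Modulo any zero of $y^{d-1}+1$, the orbit of $\alpha$ is $0\mapsto y\mapsto0$, which again has period two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uni}]
If $M\ge1$ and $\alpha_{M-1}=0$, then $(M,N)$ is not realized, because $f$ is totally ramified at $0$. Every other portrait outside $\{(0,1),(1,1)\}$ is realized, by Propositions~\ref{prop:uni1} and~\ref{prop:uni0}.

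For the last assertion, take any $\alpha\in\calK\setminus K$, and let $c$ be $\alpha+1-\alpha^d$ or $2\alpha-\alpha^d$. In both cases the places of bad reduction are the poles of $\alpha$. At such a place $|\alpha_2|_v>r_v$, so $\alpha$ is wandering. In the first case $f(\alpha)=\alpha+1$, so $(0,1)$ is not realized. In the second, $\alpha_2-\alpha_1=(2^d-1)\alpha^d$ vanishes only at zeros of $\alpha$, modulo which $\alpha$ is itself fixed. Thus $(1,1)$ is not realized.
\end{proof}

\end{document}
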